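\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\bu}{\mathbf u}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\,$\Box$\medskip}

\begin{document}

\begin{center}
{\bf\Large Pulses of Fourth Order Equations via Semiflows,\\[1ex]
with Applications to the Suspension Bridge\\[1ex] and Swift--Hohenberg Equations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip10pt

\begin{center}
\begin{minipage}{13cm}
\centerline{\large\bf Abstract}\vskip10pt
We prove that the suspension bridge equation $u''''+c^2u''+e^u-1=0$ has an even homoclinic solution for every $c\in(0,\sqrt2)$. This settles a conjecture of Chen and McKenna. We also prove that the Swift--Hohenberg equation $u''''+\beta u''+u^3-u=0$ has an even solution homoclinic to $1$ for every $\beta\in(0,\sqrt8)$. Existence was known for almost every parameter and on some subintervals.

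\medskip
Both results follow from one theorem, which is proved by a mountain pass argument for a semiflow acting on the extreme values of a profile. No Palais--Smale condition is verified. Its place is taken by an identity showing that the semiflow is stable at infinity below every energy level.

\medskip{\bf 2020 MSC:} 34C37, 37J46, 37B25, 35C07.

\medskip{\bf Running Head:} Pulses via Semiflows.
\end{minipage}
\end{center}

\bigskip
\centerline{\bf\Large Content}
\begin{enumerate}
\item[\S1] Introduction
\item[\S2] Preliminaries
\item[\S3] Laps of Zero Energy Solutions
\item[\S4] The Semiflow of Extreme Values
\item[\S5] The Suspension Bridge and Swift--Hohenberg Equations
\item[] Appendix A: From One Pulse to Infinitely Many
\end{enumerate}

\section{Introduction}

Homoclinic solutions describe localized phenomena, such as solitary waves or isolated spots on a uniform background. For conservative equations of second order they can be read off from a phase portrait. For equations of fourth order their existence is a much harder question, especially when the background is a saddle-focus and the tails oscillate.

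Two model cases have received most of the attention. The travelling waves $w=u(x-ct)$ of the suspended beam $w_{tt}+w_{xxxx}+e^w-1=0$ solve
\begin{equation}\label{sb}
u''''+c^2u''+e^u-1=0 .
\end{equation}
Following the work of McKenna and Walter \cite{MW} on a piecewise linear restoring force, Chen and McKenna \cite{CM} computed homoclinic solutions of \eqref{sb}. They conjectured that such solutions exist for every $c\in(0,\sqrt2)$, which is the range of speeds where $0$ is a saddle-focus. The second model is the stationary Swift--Hohenberg equation
\begin{equation}\label{sh}
u''''+\beta u''+u^3-u=0,\qquad \beta>0;
\end{equation}
see \cite{PT}. Its equilibria $\pm1$ are saddle-foci for $\beta<\sqrt8$, and the same question arises on this interval.

The action functionals of both equations have a mountain pass geometry. However, the potentials do not satisfy the Ambrosetti--Rabinowitz condition, and no bound for Palais--Smale sequences is known. Using Struwe's monotonicity method, Smets and van den Berg \cite{SB} obtained homoclinic solutions of both equations for {\em almost every} parameter in the above ranges. Santra and Wei \cite{SW} added Morse index estimates and covered all small parameters, approximately $c^2<0.55$ in \eqref{sb} and $\beta<0.87$ in \eqref{sh}. Computer-assisted proofs for \eqref{sb} were given for $c=1.3$ in \cite{BHMP}, and for $c^2\in[0.5,1.9]$ by van den Berg, Breden, Lessard and Murray \cite{BBLM}. Normal form theory \cite{IP} applies in unspecified neighborhoods of the upper endpoints. To our knowledge, neither problem has been solved on its whole interval.

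In this paper we solve both problems by adopting the point of view of Li, Shi and Song \cite{LSS}. They regard a mountain pass as a property of a semiflow: a connected set joining an attracting region to an exit set forces an invariant set in between. The Palais--Smale condition is replaced by {\em stability at infinity}, which says that within an energy band, orbits that are far away do not come back.

Let us describe the results more precisely. Write $\bu=(u,u',u'',u''')$.

\begin{definition}
A pulse is a nonzero solution $u$ on $\R$ such that $\bu(t)\to0$ exponentially as $|t|\to\infty$. A pulse is called simple if it is even, its critical points in $[0,\infty)$ form a sequence $0=t_0<t_1<\cdots$ tending to $\infty$, and
$$u(t_i)u(t_{i+1})<0,\qquad |u(t_{i+2})|<|u(t_i)|,\qquad i\ge0 .$$
\end{definition}

\begin{theorem}\label{t1}
For every $c\in(0,\sqrt2)$, equation \eqref{sb} has a simple pulse with $u(0)<0$ and a simple pulse with $u(0)>0$. It has infinitely many pulses that are distinct up to translation.
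\end{theorem}

\begin{theorem}\label{t2}
For every $\beta\in(0,\sqrt8)$, equation \eqref{sh} has two solutions $u>-1$ such that $u-1$ is a simple pulse, one with $u(0)<1$ and one with $u(0)>1$. It has infinitely many orbits homoclinic to $1$.
\end{theorem}

These are special cases of Theorem \ref{main} below, which covers a class of potentials.

The semiflow that we use is not the parabolic flow of the equation. We cut a profile into monotone pieces, called laps, and let only the extreme values evolve. The reduction to laps goes back to Peletier and Troy \cite{PT}. Its monotone variational structure is the twist property of van den Berg and Vandervorst \cite{BV}, and flows of this kind were used in \cite{GBV} to find periodic solutions. We prove the facts that we need about laps in Section 3.

The main difficulty is that a mountain pass orbit might spread over more and more laps while its energy stays bounded. For planar Gross--Pitaevskii waves, a similar difficulty was recently overcome by Morse index estimates \cite{GLQW}. Our argument is different. On each lap the equation reduces to a damped oscillator coupled with a Riccati equation. This leads to an identity (Lemma \ref{ident}) which appears to be new. It plays the part that the Ambrosetti--Rabinowitz condition plays in \cite[Sect.~7.1]{LSS}, and gives stability at infinity uniformly in the number of laps. The passage from one pulse to infinitely many is classical \cite{De,Ha} and is recalled in Appendix A.

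\section{Preliminaries}

\subsection{Mathematical setting and the main result}

We consider the equation
\begin{equation}\label{eq}
u''''+\beta u''+V'(u)=0,\qquad 0<\beta<2,
\end{equation}
and put $b=\beta/2\in(0,1)$ and $T=2\pi/\sqrt\beta$. Our first hypothesis is the following.

\medskip\noindent
(V1) \ $V=\frac12r^2$, where $r\in C^\infty(\R)$ is convex, $r(0)=0$, $r'(0)=1$ and $\inf r'\le0$.
\medskip

Thus $r'(s)\ge1$ and $r(s)\ge s$ for $s\ge0$. If $r$ has a negative zero, we denote it by $-L$; then $r'(-L)<0$. Otherwise we set $L=\infty$; then $r'(s)\to0$ and $r(s)=o(|s|)$ as $s\to-\infty$. In both cases $r<0$ on $(-L,0)$. The second hypothesis is

\medskip\noindent
(V2) \ $\Delta:=(r'-b)(5r'-3b)-2rr''>0$ \ on $(-L,\infty)$.

\begin{theorem}\label{main}
Assume {\rm(V1)} and {\rm(V2)}. Then \eqref{eq} has two simple pulses with values in $(-L,\infty)$, one with $u(0)<0$ and one with $u(0)>0$. Moreover, it has infinitely many pulses that are distinct up to translation.
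\end{theorem}

The Lagrangian and the conserved energy of \eqref{eq} are
$$
\cL=\tfrac12u''^2-bu'^2+V(u),\qquad H=u'u'''-\tfrac12u''^2+bu'^2+V(u).
$$
We fix $\delta\in(0,L)$ such that
\begin{equation}\label{del}
2V(s)\ge\tfrac{1+b}2s^2\quad\mbox{and}\quad sV'(s)\ge\tfrac{1+b}2s^2\qquad\mbox{for }|s|\le\delta .
\end{equation}
If $u'$ vanishes at both ends of an interval, then on that interval
\begin{equation}\label{int}
\int u'^2=-\int uu''\le\frac12\int(u^2+u''^2).
\end{equation}

\subsection{A mountain pass lemma of semiflows}

We need only an elementary form of the mountain pass theorems in \cite[Sect.~4.2]{LSS}, and we include its proof.

\begin{lemma}\label{mp}
Let $G$ be a local semiflow on a metric space. Let $E\subset N$ be closed sets, and let $O\subset N\setminus E$ be relatively open in $N$. Assume that
\begin{enumerate}
\item[$(1)$] an orbit starting in $N$ exists and stays in $N$ until it meets $E$, and an orbit starting in $E$ leaves $N$ immediately;
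\item[$(2)$] $O$ is positively invariant.
\end{enumerate}
If a connected set $Q\subset N$ meets both $O$ and $E$, then there is $z\in Q$ such that $G(\tau)z\in N\setminus(E\cup O)$ for all $\tau\ge0$.
\end{lemma}

\pf Let $Q_0$ be the set of points of $Q$ whose orbits meet $O$ without having met $E$. Let $Q_1$ be the set of those whose orbits meet $E$. These sets are nonempty, and they are disjoint by (2).

Let $z\in Q_0$. A compact arc of its orbit avoids $E$ and ends in $O$. The corresponding arcs of nearby points of $N$ avoid $E$, hence stay in $N$ and end in $O$. Now let $z\in Q_1$. Its orbit is outside $N$ at some time. The same is true of nearby orbits, which must therefore meet $E$.

Thus $Q_0$ and $Q_1$ are open in $Q$, and any $z\in Q\setminus(Q_0\cup Q_1)$ has the required property. \eop

\section{Laps of Zero Energy Solutions}

In this section we assume only (V1).

\subsection{Existence and monotonicity of laps}

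For $x\in(0,L)$ and $p\in\R$, let $u$ be the solution of \eqref{eq} with
$$\bu(0)=(-x,\,0,\,\kappa,\,p),\qquad \kappa=|r(-x)|>0 .$$
It has energy $H=0$.

\begin{lemma}\label{shoot}
The derivative $u'$ has a first positive zero $\ell\le T$. The numbers $\ell$ and $y_*=u(\ell)$ depend continuously on $(x,p)$. Where $y_*>0$, they depend smoothly on $(x,p)$, and $\partial y_*/\partial p>0$.
\end{lemma}

\pf Put $v=u'$, which is positive for small $t>0$. The relation $H=0$ reads
\begin{equation}\label{H0}
vv''=\tfrac12v'^2-bv^2-V(u).
\end{equation}
As long as $v>0$, it gives
$$(\sqrt v)''+\tfrac\beta4\sqrt v=-\tfrac12V(u)\,v^{-3/2}\le0 .$$
By Sturm comparison, $v$ cannot remain positive on an interval longer than $T$. Since $\sqrt v$ is concave, $v$ and $u$ are bounded on the interval of positivity, so the solution does not blow up there. Hence $\ell$ exists and $\ell\le T$.

Let $(x_k,p_k)\to(x,p)$. For small $\varepsilon>0$ the solutions converge in $C^3[0,\ell+\varepsilon]$. Since $v'(0)>0$ and $v>0$ on $(0,\ell)$, we have $\liminf\ell_k\ge\ell$. Suppose $\ell_k\ge\ell+\varepsilon$ along a subsequence. Then $\sqrt v$ is concave and nonnegative on $[0,\ell+\varepsilon]$ and vanishes at the interior point $\ell$, which is impossible. This proves continuity.

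Now assume $y_*>0$. By \eqref{H0} we have $v'(\ell)=-r(y_*)\neq0$, and smoothness follows from the implicit function theorem. Let $\varphi=\partial u/\partial p$, so that $\partial y_*/\partial p=\varphi(\ell)$. Differentiating $H=0$ with respect to $p$ gives
$$v\varphi'''-v'\varphi''+(v''+\beta v)\varphi'+V'(u)\varphi=0 .$$
Write $\varphi=v\psi$ on $(0,\ell)$. The terms containing $\psi$ itself cancel by \eqref{eq}, and \eqref{H0} turns the rest into
$$(v^2\psi'')'=\big(\beta v^2+4V(u)\big)\psi' .$$
The function $\psi$ is smooth at $0$, with $\psi=t^2/(6\kappa)+O(t^3)$. So $\psi'$ and $v^2\psi''$ are positive for small $t>0$, and by the last equation they are increasing on $(0,\ell)$. Near $\ell$ this gives $\psi''\ge c_0(\ell-t)^{-2}$ with $c_0>0$, whence $\psi\to+\infty$. As $\ell$ is a simple zero of $v$, we conclude that $\varphi(\ell)>0$. \eop

\begin{lemma}\label{pest}
For each $M>0$ there is $C>0$ with the following properties. If $x\le M$ and $|y_*|\le M$, then $p\le C(x+|y_*|)$. If $x\le M$ and $y_*>0$, then $p\ge-Cx$.
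\end{lemma}

\pf Let $k(t)=(1-\cos\sqrt\beta\,t)/\beta\ge0$ and $k_1(t)=\int_0^tk$. By variation of constants,
\begin{align}
u'(t)&=\kappa k'(t)+pk(t)-\int_0^tk(t-s)V'(u(s))\,ds,\label{vc1}\\
u(t)&=-x+\kappa k(t)+pk_1(t)-\int_0^tk_1(t-s)V'(u(s))\,ds.\label{vc2}
\end{align}
For the first assertion, put $\mu=\max_{[0,\ell]}|V'(u)|\le C(x+|y_*|)$. Since $k$ increases on $[0,T/2]$, \eqref{vc1} gives $u'(t)\ge(p-\mu t)k(t)$ for $t\le\min(\ell,T/2)$. Hence either $p\le\mu T/2$, or $\ell>T/2$ and
$$x+y_*\ge(p-\mu T/2)\,k_1(T/2).$$
In both cases $p\le C(x+|y_*|)$.

For the second assertion, let $t_0\in(0,\ell)$ be the zero of $u$. We have $\kappa\le Cx$, and $|V'(u)|\le Cx$ on $[0,t_0]$. So \eqref{vc2} gives
$$x\le Cx\,t_0^2+p\,k_1(t_0).$$
If $p<0$, then $t_0\ge C^{-1/2}$, and consequently $|p|\,k_1(C^{-1/2})\le CT^2x$. \eop

Fix $x\in(0,L)$. The map $p\mapsto y_*$ is continuous, and it is strictly increasing wherever it is positive. By Lemma \ref{pest}, it is nonpositive for very negative $p$ and tends to $\infty$ as $p\to\infty$. Therefore each $y>0$ is attained for exactly one value $p=p(x,y)$. We call the corresponding solution on $[0,\ell]$ the {\em lap from $-x$ to $y$}, and we set
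$$q(x,y)=u'''(\ell),\qquad S(x,y)=\int_0^\ell\cL\,dt .$$
Note that $u''=-r(u)\ne0$ at both ends of a lap. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
\int_0^\ell u'^2\,dt\ge\frac{(x+y)^2}T .
\end{equation}

\begin{proposition}\label{lap}
The functions $p,q,S$ are smooth on $(0,L)\times(0,\infty)$, and
\begin{equation}\label{tw}
S_x=-p,\qquad S_y=-q,\qquad p_y=q_x>0 .
\end{equation}
For each $M>0$ there is $C>0$ such that, for $x,y\le M$,
\begin{gather}
\max_{[0,\ell]}|\bu|\le C(x+y),\qquad |S|\le C(x+y)^2,\label{up}\\
p\ge y/C-Cx,\qquad q\ge x/C-Cy.\label{low}
\end{gather}
Finally, with $\gamma=(1-b)/(2T)$,
\begin{equation}\label{small}
S(x,y)\ge\gamma(x+y)^2\qquad\mbox{for }x,y\le\delta .
\end{equation}
\end{proposition}

\pf Smoothness and $p_y>0$ follow from Lemma \ref{shoot}. Let a dot denote differentiation along a family of laps, and let $\varphi=\dot u$. Then
$$\dot S=\cL(\ell)\,\dot\ell+\big[u''\varphi'-(u'''+\beta u')\varphi\big]_0^\ell .$$
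The boundary conditions give $\varphi(0)=-\dot x$, $\varphi'(0)=0$, $\varphi(\ell)=\dot y$ and $\varphi'(\ell)=-u''(\ell)\dot\ell$. Also $\cL(\ell)=u''(\ell)^2$. Hence $\dot S=-p\dot x-q\dot y$, which proves \eqref{tw}.

For $x,y\le M$ the lap solves a linear equation $u''''+\beta u''+a(t)u=0$ with $|a|\le C$. By Gronwall's lemma,
$$\max_{[0,\ell]}|\bu|\le C(x+|p|).$$
Together with Lemma \ref{pest} this gives \eqref{up}. It also gives $y\le C(x+|p|)$, and since $p\ge-Cx$ we obtain the first inequality in \eqref{low}.

The function $-u(\ell-t)$ solves \eqref{eq} with the potential $V(-s)$. It has initial data $(-y,0,r(y),q)$ and increases up to $x$. The second half of the proof of Lemma \ref{pest} applies to it without change and gives $q\ge-Cy$. The second inequality in \eqref{low} follows as before.

If $x,y\le\delta$, then \eqref{del} and \eqref{int} yield
$$S\ge\frac{1-b}4\int(u''^2+u^2)\ge\frac{1-b}2\int u'^2,$$
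and \eqref{small} follows from \eqref{cs}. \eop

\subsection{A Riccati equation}

On a lap we introduce the function
$$\theta=\frac{u''+r(u)}{u'} .$$
At both ends the numerator vanishes and the denominator has a simple zero. So $\theta$ is smooth on $[0,\ell]$, and
\begin{equation}\label{thend}
\theta(0)=\frac p{|r(-x)|},\qquad\theta(\ell)=-\frac q{r(y)} .
\end{equation}
Substituting $u'''=\theta'u'+\theta u''-r'(u)u'$ into the energy, we find
$$H=u'^2\big(\theta'+\tfrac12\theta^2-r'(u)+b\big).$$
Therefore every lap satisfies
\begin{equation}\label{ric}
u''=\theta u'-r(u),\qquad\theta'=r'(u)-b-\tfrac12\theta^2 .
\end{equation}
We first use this system to control large laps.

\begin{lemma}\label{large}
There are $X\in(\delta,L)$ and $Y\ge2X$ such that
$$p(X,y)>0\quad\mbox{for all }y>0,\qquad\quad q(x,Y)<0\quad\mbox{for all }x\in(0,X].$$
\end{lemma}

\pf Choose $s_0\in(0,L)$ such that $r'<b$ on $(-\infty,-s_0]$. Consider a lap with $x>s_0$ and $p\le0$. While $u\le-s_0$ we have $\theta'<0$, and hence $\theta\le0$. So $u''\le|r(u)|$ and $u'^2\le2\int_{-x}^u|r|$ on this part of the lap. It follows that
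$$T\ge\ell\ge\int_{-x}^{-s_0}\Big(2\int_{-x}^s|r|\Big)^{-1/2}ds .$$
The right side tends to $\infty$ as $x\uparrow L$. Indeed, if $L<\infty$, the inner integral is at most $C(s+L)^2$. If $L=\infty$, it is $o(x^2)$ uniformly in $s$. Thus any $X$ close enough to $L$ has the first property.

Next consider a lap with $x\le X$ and $q\ge0$, so that $\theta(\ell)\le0$. We show that $y$ is bounded. Let $u(t_0)=0$. On $[t_0,\ell]$ we have $r'(u)>b$, so $\theta'>0$ at every zero of $\theta$. Hence $\theta\le0$ and $u''\le-u$ on $[t_0,\ell]$. Then $u'^2+u^2$ is nonincreasing there, which gives $u'(t_0)\ge y$.

Let $C$ bound $|r|$ and $|r'-b|$ on $[-X,0]$, and put $d=(C+\frac12)^{-1}$. On $[0,t_0]$ we have $\theta'\ge-1/d$ whenever $0\le\theta\le1$. Since $\theta(t_0)\le0$, it follows that $\theta\le1$ on
$$D=[t_0-d,t_0]\cap[0,t_0].$$
On $D$ we then have $u''\le u'+C$, and therefore $u'+C\ge e^{-d}y$. If $y$ were large, we would get $u'>X/d$ on $D$. Then $0\notin D$, the interval $D$ has length $d$, and $u$ increases by more than $X$ on it. This is impossible. So every large $Y$ has the second property. \eop

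\section{The Semiflow of Extreme Values}

From now on we assume (V1) and (V2), and we fix $X$ and $Y$ as in Lemma \ref{large}. The constants $C$, $C_0$ and $\gamma_1$ below do not depend on the number $n$ of laps.

\subsection{Definition of the semiflow}

Fix $\epsilon\in\{0,1\}$ and $n\ge3$. We call an index $i$ a {\em trough} if $i-\epsilon$ is even, and a {\em crest} otherwise. Put $\sigma_i=-1$ at troughs and $\sigma_i=1$ at crests. The phase space is
$$\cX=\{z=(z_0,\dots,z_n):\ z_i>0\mbox{ for all }i,\ \ z_i<L\mbox{ at troughs}\}.$$
A point $z\in\cX$ represents the profile that joins the levels $\sigma_iz_i$ successively by laps, every second lap being run backwards. The profile is of class $C^2$. Let $J(z)$ be its action, that is, the sum of $S$ over these $n$ laps.

Put $f_i(s,s')=p(s,s')$ at troughs and $f_i(s,s')=q(s',s)$ at crests. Let $G$ be the local semiflow on $\cX$ generated by
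\begin{equation}\label{flow}
\dot z_i=f_i(z_i,z_{i-1})+f_i(z_i,z_{i+1}),\qquad0\le i\le n,
\end{equation}
where $z_{-1}=z_1$, $z_{n+1}=z_{n-1}$, and the dot stands for $d/d\tau$. Set $w_0=w_n=\frac12$, and $w_i=1$ otherwise. By \eqref{tw},
\begin{equation}\label{lyap}
\frac d{d\tau}J(z)=-\sum_iw_i\dot z_i^2 .
\end{equation}
For $0<i<n$, the right side of \eqref{flow} is, up to sign, the jump of $u'''$ at the $i$-th extremum of the profile. Hence the profile of an equilibrium is a solution of \eqref{eq}, with $u'=u'''=0$ at both ends.

\subsection{Positively invariant sets}

Define
\begin{align*}
N&=\{z\in\cX:\ z_i\le X\mbox{ at troughs},\ z_i\le Y\mbox{ at crests},\ z_i\ge z_{i+2}\mbox{ for }i\le n-2\},\\
E&=\{z\in N:\ z_\epsilon=X\},\\
O&=\{z\in N:\ \textstyle\max_iz_i<\delta,\ J(z)<\gamma\delta^2\}.
\end{align*}
By \eqref{low}, on $N$ we have
\begin{equation}\label{harn}
\dot z_i\ge\frac{z_{i-1}+z_{i+1}}C-2Cz_i .
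\end{equation}

\begin{lemma}\label{waz}
The sets $N$, $E$, $O$ satisfy the hypotheses of Lemma {\rm\ref{mp}}.
\end{lemma}

\pf Put $d_i=z_i-z_{i+2}$, so that $d_{-1}=d_{n-1}=0$. Since $f_{i+2}=f_i$ and $\partial f_i/\partial s'>0$, the mean value theorem gives
\begin{equation}\label{coop}
\dot d_i=a_id_i+a_i^-d_{i-1}+a_i^+d_{i+1},\qquad 0\le i\le n-2,
\end{equation}
with continuous coefficients and $a_i^\pm>0$. Hence the inequalities $d_i\ge0$ are preserved. In particular, $z_\epsilon$ remains the largest component at a trough.

As long as $z_\epsilon<X$, no component at a crest can cross $Y$, by Lemma \ref{large}. No component can reach $0$ in finite time, by \eqref{harn}. So an orbit starting in $N$ exists and stays in $N$ until it meets $E$. On $E$ we have $\dot z_\epsilon>0$, again by Lemma \ref{large}.

Finally, if $\max_iz_i=\delta$, then $J(z)\ge\gamma\delta^2$ by \eqref{small}. In view of \eqref{lyap}, the set $O$ is positively invariant. \eop

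\subsection{Stability at infinity}

We need a weight $m$ on $(-L,\infty)$ satisfying
\begin{equation}\label{m}
r\,m'+(4r'-2b)\,m=1\qquad(s\ne0).
\end{equation}
On each side of $0$, put $\nu=r^4\exp(-2b\int ds/r)$ and
$$m(s)=\frac1{\nu(s)}\int_0^s\frac{\nu}{r}.$$
Near $0$ the function $\nu$ is asymptotic to a positive multiple of $|s|^{4-2b}$, so the integral converges. Thus $m$ solves \eqref{m}, is positive, and extends continuously by $m(0)=1/(4-2b)$. By \eqref{m} we have $(mr)'=1-(3r'-2b)m$, so $mr$ is of class $C^1$. Put
$$g=2m|r| .$$

\begin{lemma}\label{ident}
The lap from $-x$ to $y$ satisfies
\begin{equation}\label{id}
3S+g(-x)\,p+g(y)\,q=\int_0^\ell m\Big[\big(\theta r+(r'-b)u'\big)^2+\Delta\,u'^2\Big]dt,
\end{equation}
where $m$, $r$, $r'$ and $\Delta$ are evaluated at $u(t)$.
\end{lemma}

\pf Put $a=r'-b$, $F=mr^2$ and $W=amr$. These are $C^1$ functions of $u$. By \eqref{m},
\begin{equation}\label{FW}
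rW=aF,\qquad F'=r-2W,\qquad 2(a-W')=m(a^2+\Delta).
\end{equation}
For the last relation, note that
$$a-W'=m\big(a(3r'-2b)-rr''\big),\qquad 2a(3r'-2b)=a^2+a(5r'-3b).$$

Since $\cL=\frac12(u''+r)^2-ru''-bu'^2$, the system \eqref{ric} gives
\begin{align*}
3\cL+3\tfrac d{dt}(ru')&=\tfrac32\theta^2u'^2+3au'^2,\\
\tfrac d{dt}(\theta u'^2)&=\tfrac32\theta^2u'^2+au'^2-2r\theta u',\\
\tfrac d{dt}(\theta F)&=aF-\tfrac12\theta^2F+F'\theta u',\\
\tfrac d{dt}(Wu')&=W'u'^2+W\theta u'-rW .
\end{align*}
Let $B=\theta u'^2+2\theta F+2Wu'-3ru'$. Combining these four relations and using \eqref{FW}, we obtain
\begin{align*}
3\cL-\frac{dB}{dt}&=F\theta^2+2(r-F'-W)\,\theta u'+2(a-W')\,u'^2+2(rW-aF)\\
&=m\big[r^2\theta^2+2ar\,\theta u'+(a^2+\Delta)u'^2\big].
\end{align*}
At the ends of the lap, $B=2\theta mr^2$. By \eqref{thend} this means $B(0)=g(-x)p$ and $B(\ell)=-g(y)q$. Integration over $[0,\ell]$ proves \eqref{id}. \eop

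Write $|z|^2=\sum_iz_i^2$, and define
$$\Lambda(z)=\sum_iw_i\int_0^{z_i}g(\sigma_is)\,ds .$$
On $N$ the function $\Lambda$ is comparable to $|z|^2$, with constants independent of $n$.

\begin{proposition}\label{stab}
There is $\gamma_1>0$, independent of $n$, such that on $N$
\begin{equation}\label{si}
\frac d{d\tau}\Lambda(z)\ge\gamma_1|z|^2-3J(z).
\end{equation}
\end{proposition}

\pf By \eqref{flow}, the derivative of $\Lambda$ is the sum of $g(-x)p+g(y)q$ over the $n$ laps of $z$. By (V2), the number $\gamma_1=T^{-1}\min_{[-X,Y]}m\Delta$ is positive. By \eqref{cs}, the right side of \eqref{id} is at least $\gamma_1(x+y)^2$. Summing over the laps gives \eqref{si}. \eop

Thus, below a given energy level, $\Lambda$ increases outside a ball whose radius does not depend on $n$. This is a uniform version of stability at infinity in the sense of \cite[Sect.~3.3]{LSS}.

\subsection{The proof of the main result}

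\noindent{\bf Proof of Theorem \ref{main}.} We divide the argument into three steps.

\medskip
{\bf Step 1.} For each $n$ there is an equilibrium in $N$ with $J\le C_0$.

\smallskip
Let $\zeta_i=2^{\epsilon-i}X$ and $Q=\{s\zeta:\ 0<s\le1\}$. Since $Y\ge2X$, the connected set $Q$ lies in $N$. It meets $E$ at $s=1$, and it meets $O$ for small $s$. By \eqref{up} we have $J\le C_0$ on $Q$, with $C_0$ independent of $n$.

Lemmas \ref{mp} and \ref{waz} provide an orbit $z(\tau)$ that starts in $Q$ and stays in $N\setminus(E\cup O)$. Since $J(z)\le Cn\max_iz_i^2$ and $z(\tau)\notin O$, the quantity $\max_iz_i(\tau)$ has a positive lower bound. Compare \eqref{harn} with the corresponding linear system, whose time-one map is a matrix with positive entries. We see that $\min_iz_i(\tau)$ has a positive lower bound for $\tau\ge1$.

The orbit therefore stays in a compact subset of $N$. By \eqref{lyap}, its $\omega$-limit set consists of equilibria with $J\le C_0$. Choose one of them and call it $z^n$.

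\medskip
{\bf Step 2.} The equilibria $z^n$ satisfy
\begin{equation}\label{unif}
|z^n|^2\le\frac{3C_0}{\gamma_1},\qquad z^n_{i\pm1}\le2C^2z^n_i,\qquad\max(z^n_0,z^n_1)>\delta .
\end{equation}

The first two estimates follow from \eqref{si} and \eqref{harn}. For the third, let $u$ be the profile of $z^n$. Multiplying \eqref{eq} by $u$ and integrating over the whole profile, we get
$$\int\big(u''^2-2bu'^2+uV'(u)\big)=0 .$$
If $|u|\le\delta$, then \eqref{del} and \eqref{int} show that this integral is positive. Hence $\max_iz_i^n>\delta$. By the definition of $N$, the maximum is attained at $i=0$ or $i=1$.

\medskip
{\bf Step 3.} Passage to the limit.

\smallskip
Along a subsequence, $z_i^n\to z_i$ for every $i$. By \eqref{unif}, all $z_i$ are positive and $\sum_iz_i^2<\infty$. Moreover $z_i\ge z_{i+2}$, and $z_i\le X<L$ at troughs. By continuity of $p$ and $q$, the right side of \eqref{flow} vanishes at $z$ for every $i\ge0$, with $z_{-1}=z_1$.

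The laps of $z$ therefore fit together into a solution $u$ of \eqref{eq} with
$$u(0)=\sigma_0z_0,\qquad u'(0)=u'''(0)=0 .$$
By \eqref{up}, each lap has length at least $1/C$, so $u$ is defined on $[0,\infty)$. By \eqref{up} again, $\bu(t)\to0$ as $t\to\infty$. The convergence is exponential because the origin is hyperbolic. Thus the even extension of $u$ is a pulse, and $u\ge-X>-L$.

It remains to check that $d_i=z_i-z_{i+2}$ is strictly positive. The numbers $d_i$ are nonnegative, and they satisfy \eqref{coop} with zero left side for all $i\ge0$. If one of them vanished, so would all the following ones. This contradicts the fact that $0<z_i\to0$. Hence $u$ is simple.

The choices $\epsilon=0$ and $\epsilon=1$ give $u(0)<0$ and $u(0)>0$, respectively. The last assertion of the theorem follows from Lemma A1 in Appendix A. \eop

\section{The Suspension Bridge and Swift--Hohenberg Equations}

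In this section we verify (V1) and (V2) for the two models.

\subsection{The suspension bridge equation}

\noindent{\bf Proof of Theorem \ref{t1}.} Here $\beta=c^2$ and $V(s)=e^s-1-s$. The function $r(s)=\mbox{sgn}(s)\sqrt{2V(s)}$ is smooth, with $r'>0$, $r'(0)=1$ and $r'(s)\to0$ as $s\to-\infty$. We have $L=\infty$ and
\begin{equation}\label{rel}
V''=r'^2+rr''=1+rr' .
\end{equation}

Consider the function
$$\chi(s)=s-\frac{r}{r'}=s\coth\frac s2-2 .$$
It is even and nonnegative. It is convex, because $\chi''=\chi/(2\sinh^2\frac s2)$. Since $\chi'=rr''/r'^2$, it follows that $r$ is convex, so (V1) holds. It also follows that
\begin{equation}\label{mono}
V''/r'^2=1+\chi'\quad\mbox{is nondecreasing.}
\end{equation}

Next let $\phi=3(r'-1)-r$. Then $\phi(0)=0$, and by \eqref{rel},
$$r\phi'+(r'+1)\phi=r(r'-1)\ge0 .$$
Wherever $\phi<0$, the derivative $\phi'$ has the sign of $s$. So $\phi$ cannot become negative as we move away from $0$ in either direction. Hence $r\le3(r'-1)$, and \eqref{rel} gives
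\begin{equation}\label{tan}
V''\le3r'^2-3r'+1 .
\end{equation}

We now check (V2). By \eqref{rel},
$$\Delta=7r'^2-8br'+3b^2-2V'' .$$
Where $r'\ge\frac34$, this expression is strictly decreasing in $b\in(0,1]$. Since $b<1$, \eqref{tan} yields
$$\Delta>7r'^2-8r'+3-2V''\ge(r'-1)^2\ge0 .$$
At the point where $r'=\frac34$, \eqref{tan} gives $V''/r'^2\le\frac79$. By \eqref{mono}, the same bound holds wherever $r'\le\frac34$. At such points
$$\Delta=3\big(b-\tfrac43r'\big)^2+\tfrac53r'^2-2V''\ge\tfrac19r'^2>0 .$$
Thus (V2) holds for every $c\in(0,\sqrt2)$, and Theorem \ref{main} applies. \eop

\subsection{The Swift--Hohenberg equation}

We begin with a simple sufficient condition for (V2).

\begin{lemma}\label{suff}
If {\rm(V1)} holds and $r'''\le0$ on $(-L,\infty)$, then {\rm(V2)} holds for every $\beta\in(0,2)$.
\end{lemma}

\pf The function $r'^2-1-2rr''$ vanishes at $0$, and its derivative is $-2rr'''$. So it is nonnegative on $(-L,\infty)$. Therefore
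$$\Delta\ge4(r'-b)^2+1-b^2>0 .\quad\Box$$

\noindent{\bf Proof of Theorem \ref{t2}.} Put $u(t)=1+w(2^{1/4}t)$. Then \eqref{sh} becomes
$$w''''+\frac\beta{\sqrt2}\,w''+V'(w)=0,\qquad V=\tfrac12r^2,\quad r(s)=s+\tfrac12s^2 ,$$
and $\beta/\sqrt2\in(0,2)$. Condition (V1) holds with $L=2$, and (V2) holds by Lemma \ref{suff}. The conclusion follows from Theorem \ref{main}, since $w>-2$ means $u>-1$. \eop

\begin{remark}
At the endpoint $b=1$, Taylor expansion gives
$$\Delta(s)=\tfrac14\Big(\tfrac{19}9V'''(0)^2-V''''(0)\Big)s^2+O(s^3).$$
Positivity of this coefficient is the usual condition for small pulses to bifurcate from $\beta=2$; cf.\ \cite{IP}. In this sense {\rm(V2)} is a global form of the local bifurcation condition.
\end{remark}

\bigskip
\begin{center}{\bf\large Appendix A: From One Pulse to Infinitely Many}\end{center}

The following fact is well known for saddle-foci; see Devaney \cite{De} and H\"arterich \cite{Ha}. We give a proof to make clear that no transversality is required.

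\medskip\noindent
{\bf Lemma A1.} {\em Assume {\rm(V1)}. If \eqref{eq} has a pulse, then it has infinitely many pulses that are distinct up to translation.}

\medskip
\pf The eigenvalues at the origin are $\pm\alpha\pm i\omega$ with $\alpha,\omega>0$. The system is reversible under $R\bu=(u,-u',u'',-u''')$. Choose local coordinates $(\xi,\eta)\in\mathbb C^2$ in which the local stable and unstable manifolds are $\{\eta=0\}$ and $\{\xi=0\}$, and $R(\xi,\eta)=(\eta,\xi)$. With $\lambda=-\alpha+i\omega$ and $\rho=|\xi|+|\eta|$, we then have
$$\xi'=\lambda\xi+O(\rho|\xi|),\qquad\eta'=-\lambda\eta+O(\rho|\eta|),\qquad H=\mbox{Re}\,(h_0\xi\eta)+O(\rho|\xi||\eta|),$$
where $h_0\ne0$. The last formula holds because $H$ vanishes on both manifolds and its quadratic part is invariant under the linear flow.

Work in a small polydisc around the origin. There $|\xi|$ decreases, $|\eta|$ increases, and $\arg\xi$ increases at a rate at least $\omega/2$. Moreover, on $\{H=0,\ \xi\eta\ne0\}$ we have $|\cos\arg(h_0\xi\eta)|<\frac12$.

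Take an arc of a small circle $\{\xi=0,\ |\eta|=\mbox{const}\}$ that starts on the given homoclinic orbit. Its points lie on distinct orbits of the unstable manifold. Transport it by the flow for a fixed time, so as to obtain an arc $P(s)$, $0\le s\le s_1$, inside the polydisc with $\eta(P(0))=0$. If $\eta(P(s))=0$ for infinitely many $s$, we are done.

Otherwise we may assume that $0<|\eta(P(s))|<|\xi(P(s))|$ for $0<s\le s_1$. The orbit of $P(s)$ then reaches the set $\{|\xi|=|\eta|\}$ at a first time $t(s)$. This time is continuous in $s$ and tends to $\infty$ as $s\to0$. At the point reached, continuous branches of the arguments satisfy $\arg\xi\to\infty$, while $\arg(\xi\eta)$ stays bounded. Hence
$$\arg\xi-\arg\eta=2\arg\xi-\arg(\xi\eta)\to\infty\qquad\mbox{as }s\to0 .$$
So for infinitely many $s$ this point satisfies $\xi=\eta$, that is, it is fixed by $R$. An orbit of the unstable manifold that meets a fixed point of $R$ is homoclinic. \eop

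\end{document}
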